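\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nr}{nr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

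\title{Vanishing of eigenfunctions on totally geodesic submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed hyperbolic $5$-manifold with a simple closed geodesic on which almost all members of a basis of Laplace eigenfunctions vanish identically. So in negative curvature a submanifold need not be good, in the sense of Toth and Zelditch, for any subsequence of positive density.

More generally, on a compact congruence hyperbolic manifold defined by a quadratic form, quantum ergodic restriction fails for every rational totally geodesic submanifold of codimension at least two. If the codimension exceeds the dimension by two or more, then a set of Hecke--Maass forms of density zero carries a positive proportion of the restricted mass.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and earlier work}
Let $M$ be a closed Riemannian $n$-manifold. Let $(\varphi_j)$ be an orthogonal basis of $L^2(M)$ with $\Delta\varphi_j+t_j^2\varphi_j=0$ and $t_j\ge0$, normalized so that $|\varphi_j|^2$ has mean value $1$. Write $N(T)\asymp T^n$ for the number of $j$ with $t_j\le T$. For a compact submanifold $Y$, put
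\begin{equation*}
 \mu_j=\frac{1}{\vol(Y)}\int_Y|\varphi_j|^2 .
\end{equation*}
By the local Weyl law, $\mu_j$ is $1$ on average. The quantum ergodic restriction theorem of Toth and Zelditch \cite{TZ13} and Dyatlov and Zworski \cite{DZ} says much more when the geodesic flow is ergodic and $Y$ is a hypersurface satisfying an asymmetry condition. In that case, for every choice of basis,
\begin{equation}\label{eq:QER}
 \mu_j\to1\quad\text{along a subsequence of density one.}
\end{equation}

Bourgain and Rudnick \cite{BR} raised the opposite question of where eigenfunctions can persistently vanish. Toth and Zelditch \cite{TZ21} call $Y$ \emph{good} for a subsequence if $\mu_j\ge e^{-Ct_j}$ along it, and they show that this implies the bound $O(t_j)$ for the number of zeros on an analytic curve in an analytic manifold of any dimension. They pose the problem of characterizing the submanifolds that are bad for a subsequence of positive density, and they prove that this does not happen for asymmetric hypersurfaces when the flow is ergodic.

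These criteria are confined to hypersurfaces. There, restriction is bounded on eigenfunctions away from the tangential directions, and so a positive proportion of the $\mu_j$ are bounded below even without asymmetry. In higher codimension this argument is lost, and so is its conclusion. For example, almost all members of the usual basis of spherical harmonics on $S^3$ vanish on a certain great circle, because a circle of rotations fixes it. A closed negatively curved manifold has only finitely many isometries. If $s$ of them fix $Y$ pointwise, they force vanishing on $Y$ for a proportion $1-1/s$ of the spectrum, and no more. One is left with the following question.

\smallskip
\emph{In a closed negatively curved manifold, is every submanifold good for a positive proportion of the eigenfunctions?}
\smallskip

The closest earlier work concerns points. Rudnick and Sarnak \cite{RS} showed that on certain arithmetic quotients of $\HH^3$ a weighted sum of finitely many point values vanishes on every eigenfunction orthogonal to the theta lifts. Their method was extended to larger orthogonal groups by Donnelly \cite{Don} and by Brumley and Marshall \cite{BM2}, who also announce results on large Fourier coefficients along geodesics. We know of no earlier answer to the question when $1\le\dim Y\le n-2$.

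\subsection{The main vanishing result}
The answer is negative, even in constant curvature.

\begin{theorem}\label{thm:exact}
There exist a closed hyperbolic $5$-manifold $M$, a simple closed geodesic $Y\subset M$, a basis $(\varphi_j)$ as above, and $\delta>0$ such that
\begin{equation*}
 \#\{j: t_j\le T,\ \varphi_j|_Y\not\equiv0\}\ll T^{5-\delta}.
\end{equation*}
The same holds for a point in a closed hyperbolic $3$-manifold, with the bound $T^{3-\delta}$.
\end{theorem}

The theorem can be stated without a basis: the ranks of the restriction map on the eigenspaces of frequency at most $T$ add up to $O(T^{5-\delta})$. In particular the basis may be taken real-valued. The few eigenfunctions that do not vanish on $Y$ account for the whole of the local Weyl law there.

In dimensions four and six we obtain decay in place of exact vanishing.

\begin{theorem}\label{thm:decay}
There exist a closed hyperbolic $4$-manifold, a simple closed geodesic $Y$ in it, and a basis $(\varphi_j)$ such that $\mu_j\to0$ along a subsequence of density one. The same holds for an embedded closed totally geodesic surface in a closed hyperbolic $6$-manifold.
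\end{theorem}

\subsection{Rational submanifolds in general}\label{sec:general}
Let $F\subset\R$ be a totally real number field with ring of integers $\cO$. Let $(V,Q)$ be an anisotropic quadratic space over $F$ of dimension $n+1\ge4$, with signature $(n,1)$ at the given real place and positive definite at the others. Let $\HH^n$ be one sheet of $\{x\in V_\R:Q(x)=-1\}$, let $G=\SO(V)$, and let $G(F)^+$ be the subgroup of $G(F)$ preserving $\HH^n$. Fix a compact open subgroup $K=\prod_vK_v$ of $G(\A_f)$ such that
\begin{equation*}
 \Gamma=G(F)^+\cap K
\end{equation*}
is torsion-free. Then $M=\Gamma\backslash\HH^n$ is a closed hyperbolic manifold.

Suppose that $p$ is an odd prime of $F$, that $K_p$ is the stabilizer of a self-dual lattice, and that $G(F_p)\subset G(F)^+K$. Then the spherical Hecke algebra at $p$ acts on $L^2(M)$. All these operators are normal and commute with each other and with $\Delta$. We call $(\varphi_j)$ a \emph{Hecke basis} if it diagonalizes them.

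Now let $V=U\oplus W$ be an orthogonal decomposition over $F$, with $U$ totally positive definite. Write
\begin{equation*}
 \dim U=k,\qquad \dim W=m+1,\qquad n=k+m .
\end{equation*}
The subspace $\HH^m=\HH^n\cap W_\R$ projects to a closed immersed totally geodesic submanifold $Y$ of dimension $m$ and codimension $k$. We call such a submanifold \emph{rational}.

\begin{theorem}\label{thm:general}
Let $(\varphi_j)$ be a Hecke basis and let $Y$ be rational of codimension $k\ge2$. There are an integer $h\ge1$ and totally geodesic isometric immersions $\iota_1,\dots,\iota_h:\HH^m\to M$, the first of which is the projection onto $Y$, such that the following hold.
\begin{enumerate}
\item[(a)] The statement \eqref{eq:QER} is false.
\item[(b)] If $k\ge m+2$, there is a set of indices $\cE$ of density zero with
\begin{equation*}
 \liminf_{T\to\infty}\frac1{N(T)}\sum_{t_j\le T,\ j\in\cE}\mu_j\ \ge\ \frac1h .
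\end{equation*}
\item[(c)] If $k\ge m+3$ and $n$ is odd, then for some $\delta>0$ the function $\sum_{i=1}^h\varphi_j\circ\iota_i$ vanishes identically for all but $O(T^{n-\delta})$ of the $j$ with $t_j\le T$.
\end{enumerate}
\end{theorem}

\subsection{Overview}
The group $H=\SO(U)$ fixes $\HH^m$ pointwise. Although $M$ has few isometries, infinitely many elements of $H(F)$ occur as branches of Hecke correspondences. So many of the Hecke translates of a point of $Y$ coincide with that point, and $\mu_j$ is correlated with the Hecke eigenvalues of $\varphi_j$. This gives (a). That such a correlation obstructs quantum ergodic restriction was observed by Young \cite{Young}, who established it for the Eisenstein series on rational vertical geodesics of the modular surface and conjectured it for cusp forms. Correlations of the same kind are used to produce large point values in \cite{Mil} and \cite{BM1}.

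The integer $h$ is a class number of $H$. The natural object for (b) and (c) is the period
\begin{equation}\label{eq:period}
 Pf=\frac1h\sum_{i=1}^h f\circ\iota_i ,
\end{equation}
which is a function on $\HH^m$. Let $\nu_j$ be the mean value of $|P\varphi_j|^2$ over a fixed fundamental domain for $Y$. Weighting the spectrum by $\nu_j$ shifts the mean of a normalized Hecke eigenvalue at a prime of norm $q$ by about $q^{(k-m-3)/2}$. When $k\ge m+2$ the squares of these shifts have a divergent sum. As in Kakutani's theorem on product measures \cite{Kak}, the weighted and unweighted distributions are then mutually singular. This is the content of the following result.

\begin{proposition}\label{prop:singular}
If $k\ge m+2$, there is a set $\cE$ of density zero such that
\begin{equation*}
 \sum_{t_j\le T,\ j\notin\cE}\nu_j=o(N(T)).
\end{equation*}
\end{proposition}

For (c) we use the two families of maximal isotropic subspaces in a quadratic space of even dimension. They give two Hecke operators at each suitable prime, and a short argument with reflections shows that $P$ annihilates the difference $D_p$. Hence $P\varphi_j=0$ unless $D_p\varphi_j=0$ for every such $p$, and a sieve bounds the number of $j$ for which this happens. The condition $D_p\varphi_j=0$ is what one expects of a theta lift from $\mathrm{Sp}_{2m+2}$, in line with \cite{RS} and \cite{Ral}, but the proof does not use the theta correspondence.

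It remains to arrange that $h=1$ while keeping $\Gamma$ torsion-free.

\begin{proposition}\label{prop:classone}
For $k\in\{3,4\}$ and every $m\ge0$, the data of Section \ref{sec:general} can be chosen over $F=\Q(\sqrt5)$ so that $h=1$ and $Y$ is embedded.
\end{proposition}

Here we use the icosians with a congruence condition at $2$, much as Lubotzky, Phillips and Sarnak \cite{LPS} use integral quaternions to obtain a simply transitive action on a tree.

When $h=1$ we have $P\varphi_j=\varphi_j|_Y$ and $\nu_j=\mu_j$. Thus Theorem \ref{thm:exact} follows from Theorem \ref{thm:general}(c) and Proposition \ref{prop:classone} with $(k,m)=(4,1)$ and $(3,0)$. Theorem \ref{thm:decay} follows from Propositions \ref{prop:singular} and \ref{prop:classone} with $(k,m)=(3,1)$ and $(4,2)$, since a nonnegative sequence with mean tending to zero tends to zero along a set of density one.

We prove Theorem \ref{thm:general}(a) in Section \ref{sec:averages}, Proposition \ref{prop:singular} and part (b) in Section \ref{sec:loss}, part (c) in Section \ref{sec:exact}, and Proposition \ref{prop:classone} in Section \ref{sec:icosians}.

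\subsection{Remarks on the scope of the results}
Our statements concern Hecke bases. This is enough for a counterexample, since the theorems on hypersurfaces hold for every basis. We make no claim about arbitrary bases, because large multiplicities cannot at present be excluded. Nor do we obtain the full characterization asked for in \cite{TZ21}. In particular, it remains possible that \eqref{eq:QER} holds for submanifolds of positive dimension that are not fixed by any nontrivial element of the commensurator.

\section{Notation and first steps}

\subsection{Notation}\label{sec:notation}
Implied constants may depend on $V$, $K$ and $U$, but not on the primes $p$ introduced below. Let $b$ be the bilinear form with $b(x,x)=Q(x)$. Choose $\cO$-lattices $\Lambda_U\subset U$ and $\Lambda_W\subset W$, and put $\Lambda=\Lambda_U\oplus\Lambda_W$.

Let $\fm$ be a nonzero ideal divisible by $8$, by every prime $v$ at which $\Lambda_v$ is not self-dual or $K_v\ne\SO(\Lambda_v)$, and by the finite part of the conductor of $F(\sqrt{-1},\sqrt{\det U},\sqrt{\det V})/F$. Let $\cP$ be the set of prime ideals $p$ having a totally positive generator $\varpi=\varpi_p\equiv1\pmod\fm$, and write $q$ for the norm of $p$. By the prime ideal theorem for ray classes,
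\begin{equation}\label{eq:primes}
 \#\{p\in\cP:q\le X\}\asymp X/\log X
\end{equation}
for large $X$. Each $\varpi$ is a square in $F_v$ for every $v\mid\fm$. By class field theory $-1$, $\det U$ and $\det V$ are squares in $F_p$, so $U_p$ and $V_p$ are split.

For $p\in\cP$ let $\cL_p$ be the set of self-dual lattices in $V_p$. Such lattices are all isometric \cite[\S92]{OM} and each is preserved by a reflection, so $\cL_p=G(F_p)/K_p$. For the same reason the orbit $\cL_p^H=H(F_p)\Lambda_p$ consists of the lattices $L_U\oplus\Lambda_{W,p}$ with $L_U$ self-dual in $U_p$. Let $\cL$, $\cL^H$, $G_\cP$ and $H_\cP$ be the restricted products over $p\in\cP$ of $\cL_p$, $\cL_p^H$, $G(F_p)$ and $H(F_p)$. We denote the base point of $\cL$ by $\Lambda$ again. Finally, set
\begin{equation*}
 \Gamma_\cP=\{\gamma\in G(F)^+:\gamma\in K_v\text{ for all finite }v\notin\cP\},\qquad R=\Gamma_\cP\cap H(F).
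\end{equation*}

\subsection{Hecke operators and the period}

\begin{lemma}\label{lem:transitive}
We have $G_\cP\subset G(F)^+K$. Consequently $\Gamma_\cP$ acts transitively on $\cL$.
\end{lemma}

\begin{proof}
Let $\theta$ be the spinor norm. We use three standard facts. Every totally positive element of $F$ is a spinor norm from $G(F)$ \cite[101:8]{OM}. Every unit of $F_v$ is a spinor norm from $K_v$ if $v\nmid\fm$ \cite[92:5]{OM}. The group $\Spin(V)(F)$ is dense in $\Spin(V)(\A_f)$ \cite[Theorem 7.12]{PR}.

Let $g\in G_\cP$, and let $a$ be the product of the $\varpi_p$ for which $\theta(g_p)$ has odd valuation. Choose $\gamma\in G(F)$ with $\theta(\gamma)=a$. Since $a>0$, we have $\gamma\in G(F)^+$. The spinor norm of $\gamma^{-1}g\in G(\A_f)$ is a square at each $v\mid\fm$ and has even valuation elsewhere. Hence $\gamma^{-1}gK$ meets the image of $\Spin(V)(\A_f)$, and by density it meets the image of $\Spin(V)(F)$. So $g\in\gamma'K$ for some $\gamma'\in G(F)^+$. This $\gamma'$ lies in $\Gamma_\cP$, and $\gamma'\Lambda=g\Lambda$.
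\end{proof}

The stabilizer of $\Lambda$ in $\Gamma_\cP$ is $\Gamma$, so
\begin{equation*}
 M=\Gamma_\cP\backslash(\HH^n\times\cL).
\end{equation*}
We write $[x,L]$ for the class of $(x,L)$. Let $\cH$ be the algebra of $G_\cP$-invariant kernels $\tau(L,L')$ on $\cL\times\cL$ that are finitely supported in $L'$ for each $L$. It is the tensor product of the commutative spherical Hecke algebras $\cH_p$, and it acts on functions on $M$ by
\begin{equation*}
 (\tau f)[x,L]=\sum_{L'}\tau(L,L')f[x,L'].
\end{equation*}
The adjoint is $\tau^*(L,L')=\overline{\tau(L',L)}$. We write $\tau\varphi_j=\lambda_j(\tau)\varphi_j$, and note that $\lambda_j(\tau)$ is bounded for fixed $\tau$.

The set $R\backslash\cL^H$ injects into $H(F)\backslash H(\A_f)/(K\cap H(\A_f))$, which is finite \cite[Theorem 5.1]{PR}. Let $L_1=\Lambda,L_2,\dots,L_h$ represent its elements, and define
\begin{equation*}
 \iota_i(y)=[y,L_i]\qquad(y\in\HH^m).
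\end{equation*}
These are the integer $h$ and the immersions of Theorem \ref{thm:general}.

The action of $R$ on $\cL^H$ is free, because a stabilizer lies in a conjugate of $\Gamma$ and fixes a point of $\HH^n$. Therefore the $h$ orbits of $K\cap H_\cP$ on $R\backslash H_\cP$ have equal mass for the invariant probability measure $dg$, and \eqref{eq:period} becomes
\begin{equation}\label{eq:periodintegral}
 Pf(y)=\int_{R\backslash H_\cP}f[y,g\Lambda]\,dg .
\end{equation}

Two linear functionals on $\cH$ will appear repeatedly:
\begin{equation*}
 I_0(\tau)=\tau(\Lambda,\Lambda),\qquad I_1(\tau)=\sum_{L\in\cL^H}\tau(\Lambda,L).
\end{equation*}
Both take the value $1$ on the identity. Both satisfy $I(\tau\tau')=I(\tau)I(\tau')$ when $\tau\in\cH_p$ and $\tau'\in\cH_{p'}$ with $p\ne p'$.

\subsection{Tools from the literature}
The heat kernel
\begin{equation*}
 \kappa_s(z,z')=\frac1{\vol(M)}\sum_je^{-st_j^2}\varphi_j(z)\overline{\varphi_j(z')}
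\end{equation*}
satisfies, uniformly on $M$,
\begin{equation}\label{eq:heat}
 \kappa_s(z,z)\sim(4\pi s)^{-n/2}\quad(s\to0),\qquad
 0\le\kappa_s(z,z')\ll s^{-n/2}e^{-d(z,z')^2/(5s)}\quad(0<s\le1).
\end{equation}
For a sequence $c_j$, write $\E_T(c_j)=N(T)^{-1}\sum_{t_j\le T}c_j$. Since $\sum_je^{-st_j^2}$ is asymptotic to a multiple of $s^{-n/2}$, Karamata's Tauberian theorem takes the following form.

\begin{lemma}[Karamata]\label{lem:karamata}
If $c_j\ge0$ and $\sum_jc_je^{-st_j^2}\big/\sum_je^{-st_j^2}\to c<\infty$ as $s\to0$, then $\E_T(c_j)\to c$ as $T\to\infty$.
\end{lemma}

Two lattices $L,L'\in\cL_p$ are \emph{neighbors} if $L\cap L'$ has index $q$ in each of them.

\begin{lemma}[Kneser \cite{Kne}]\label{lem:kneser}
The neighbors of $L\in\cL_p$ correspond bijectively to the isotropic lines in $L/\varpi L$. If $v\in L$ is any isotropic vector whose reduction spans a given line, then the corresponding neighbor is
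\begin{equation*}
 L(v)=\{x\in L:b(x,v)\equiv0\bmod\varpi\}+\cO_p\,\varpi^{-1}v .
\end{equation*}
\end{lemma}

\begin{lemma}[Macdonald \cite{Mac}]\label{lem:macdonald}
Fix a dominant cocharacter $\xi$ of the split group $\SO_{n+1}$. Let $S=K_p\xi(\varpi)\Lambda_p$, and let $\tau\in\cH_p$ be such that $\tau(\Lambda_p,\cdot)$ is the indicator function of $S$. Then the norm of $\tau$ on $\ell^2(\cL_p)$ is $O(|S|^{1/2})$, uniformly in $p$.
\end{lemma}

Indeed, let $\rho$ be half the sum of the positive roots. Macdonald's formula expresses the Satake transform of $\tau$ as $q^{\langle\rho,\xi\rangle}$ times a Laurent polynomial whose coefficients are fixed polynomials in $1/q$. The norm is the maximum modulus of this transform on the compact dual torus, and $|S|\ge q^{2\langle\rho,\xi\rangle}$.

\section{Averages over the spectrum}\label{sec:averages}
In this section we compute the means of the Hecke eigenvalues, with and without weights coming from $Y$, and we prove Theorem \ref{thm:general}(a). Let $\cF\subset\HH^n$ and $\cF_Y\subset\HH^m$ be bounded fundamental domains for $M$ and $Y$. We normalize the measure $dy$ on $\HH^m$ so that $\cF_Y$ has mass $1$.

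\subsection{Unweighted averages}
The next lemma is a quantitative form of a familiar fact (compare \cite{Sar}). Say that $\tau\in\cH$ has \emph{height at most} $B$ if $\sum_L|\tau(\Lambda,L)|\le B$, and if for each $L$ with $\tau(\Lambda,L)\ne0$ there is a positive integer $c\le B$ with $cL\subset\Lambda$.

\begin{lemma}\label{lem:trace}
If $\tau$ has height at most $B$, and $T\ge1$, then
\begin{equation}\label{eq:trace}
 \sum_j\lambda_j(\tau)e^{-t_j^2/T^2}=I_0(\tau)\sum_je^{-t_j^2/T^2}+O\big(B^{[F:\Q]+1}T^{n-1/2}\big).
\end{equation}
In particular $\E_T(\lambda_j(\tau))\to I_0(\tau)$ for every $\tau\in\cH$.
\end{lemma}

\begin{proof}
With $s=T^{-2}$, the left side of \eqref{eq:trace} equals
\begin{equation*}
 \sum_L\tau(\Lambda,L)\int_\cF\kappa_s([x,L],[x,\Lambda])\,dx .
\end{equation*}
The term $L=\Lambda$ is the main term. Fix $L\ne\Lambda$ with $\tau(\Lambda,L)\neq0$. By \eqref{eq:heat} the integrand is $O(T^n)$. It is $O(T^ne^{-T/5})$ unless there is $\gamma\in\Gamma_\cP$ with $\gamma\Lambda=L$ and $d(x,\gamma x)\le T^{-1/2}$. The elements $\gamma$ that occur in this way lie in a single coset of $\Gamma$ and in a fixed compact subset of $G(\R)$, so there are $O(1)$ of them.

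Consider one such $\gamma$, and note that $\gamma\ne1$. In a fixed $F$-basis of $V$, the entries of $\gamma-1$ have a common integer denominator $O(B)$ and are bounded at every real place. Taking norms shows that a nonzero entry has absolute value $\gg B^{-[F:\Q]}$. Therefore the condition $d(x,\gamma x)\le T^{-1/2}$ places $x\in\cF$ within Euclidean distance $\varepsilon\ll B^{[F:\Q]}T^{-1/2}$ of a hyperplane through the origin of $V_\R$. The hyperbolic volume of a subset of $\cF$ is proportional to the Lebesgue measure of the cone joining it to the origin. So these $x$ have volume $O(\varepsilon)$, which gives \eqref{eq:trace}.

By polarization, every $\tau$ is a linear combination of operators $\sigma\sigma^*$. These have nonnegative eigenvalues, so the last assertion follows from Lemma \ref{lem:karamata}.
\end{proof}

\subsection{Weighted averages}

\begin{lemma}\label{lem:weighted}
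For $\tau\in\cH$ and $L',L''\in\cL$, we have
\begin{equation}\label{eq:weighted}
 \lim_{T\to\infty}\E_T\Big(\lambda_j(\tau)\int_{\cF_Y}\varphi_j[y,L']\,\overline{\varphi_j[y,L'']}\,dy\Big)=\sum_{L\in RL''}\tau(L',L).
\end{equation}
\end{lemma}

\begin{proof}
An element of $\Gamma_\cP$ outside $R$ does not act trivially on $W$. Its fixed points in $\HH^m$ therefore form a null set, which is empty if $m=0$. Since $\Gamma_\cP$ is countable, almost every $y\in\HH^m$ has stabilizer $R$. For such $y$ we have $[y,L]=[y,L'']$ if and only if $L\in RL''$.

Let $c_j$ be the sequence being averaged in \eqref{eq:weighted}. Then
\begin{equation*}
 \sum_jc_je^{-st_j^2}=\vol(M)\sum_L\tau(L',L)\int_{\cF_Y}\kappa_s([y,L],[y,L''])\,dy .
\end{equation*}
Divide by $\sum_je^{-st_j^2}\sim\vol(M)(4\pi s)^{-n/2}$. By \eqref{eq:heat} and dominated convergence, the quotient tends to the right side of \eqref{eq:weighted} as $s\to0$.

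Finally, $c_j$ is a linear combination of the nonnegative sequences
\begin{equation*}
 \lambda_j(\sigma\sigma^*)\int_{\cF_Y}\big|\varphi_j[y,L']+\zeta\varphi_j[y,L'']\big|^2dy,\qquad \sigma\in\cH,\quad\zeta^4=1 .
\end{equation*}
After expanding the square, the previous paragraph applies to each of these. Lemma \ref{lem:karamata} completes the proof.
\end{proof}

Summing \eqref{eq:weighted} over the representatives $L_i$, and using the $H_\cP$-invariance of $\tau$ and $\cL^H$, we obtain
\begin{equation}\label{eq:threelimits}
 \E_T(\mu_j)\to1,\qquad
 \E_T\Big(\int_{\cF_Y}\varphi_j[y,\Lambda]\,\overline{P\varphi_j(y)}\,dy\Big)\to\frac1h,\qquad
 \E_T(\lambda_j(\tau)\nu_j)\to\frac{I_1(\tau)}h .
\end{equation}

\subsection{Proof of Theorem \ref{thm:general}(a)}
Since $k\ge2$ and $U_p$ is split, $H(F_p)$ is not compact and $\cL^H$ is infinite. As $R$ acts freely with finitely many orbits, there is $L_*\ne\Lambda$ in $R\Lambda$. Let $\tau$ be the indicator function of the $G_\cP$-orbit of $(\Lambda,L_*)$. Then $I_0(\tau)=0$, so Lemmas \ref{lem:trace} and \ref{lem:weighted} give
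\begin{equation}\label{eq:correlation}
 \lim_{T\to\infty}\E_T\big(\lambda_j(\tau)(\mu_j-1)\big)=\sum_{L\in R\Lambda}\tau(\Lambda,L)\ge1 .
\end{equation}
Suppose that \eqref{eq:QER} holds. The bounded sequence $\max(1-\mu_j,0)$ then has mean tending to $0$. Together with $\E_T(\mu_j)\to1$, this implies $\E_T(|\mu_j-1|)\to0$. Since $\lambda_j(\tau)$ is bounded, this contradicts \eqref{eq:correlation}.\qed

\section{The range $k\ge m+2$: loss of mass}\label{sec:loss}

\subsection{Counting neighbors}
Let $T_p\in\cH_p$ be the operator that sums over neighbors. It is self-adjoint. Let $d_p$ and $e_p$ be the numbers of isotropic lines in $\Lambda/\varpi\Lambda$ and in $\Lambda_U/\varpi\Lambda_U$. Both spaces are split, so
\begin{equation}\label{eq:degrees}
 d_p\asymp q^{n-1},\qquad e_p\asymp q^{k-2}.
\end{equation}

\begin{lemma}\label{lem:moments}
We have $I_0(T_p)=0$, $I_0(T_p^2)=d_p$, $I_1(T_p)=e_p$ and $I_1(T_p^2)\le e_p^2+2d_p$.
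\end{lemma}

\begin{proof}
The statements about $I_0$ are immediate from Lemma \ref{lem:kneser}. For the rest we work over $\cO_p$ and drop the subscript $p$ on lattices. Let $L'=\Lambda(v)$ be a neighbor of $\Lambda$, and write $v=u+w$ with $u\in\Lambda_U$ and $w\in\Lambda_W$.

If $w\in\varpi\Lambda_W$, then by Hensel's lemma we may choose $v$ in $U$, and so $L'\in\cL_p^H$. If $w\notin\varpi\Lambda_W$, then the projection of $L'$ to $W$ contains $\varpi^{-1}w$, and so $L'\notin\cL_p^H$. Hence $\Lambda$ has exactly $e_p$ neighbors in $\cL_p^H$. By transitivity, so does every other member of $\cL_p^H$. This gives $I_1(T_p)=e_p$. It now suffices to show that a neighbor $L'\notin\cL_p^H$ of $\Lambda$ has at most two neighbors in $\cL_p^H$.

Since $w\notin\varpi\Lambda_W$, any vector of $\Lambda_U$ can be made orthogonal to $v$ by adding a vector of $\Lambda_W$. So the projection of $L'$ to $U$ is
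\begin{equation*}
 N=\Lambda_U+\cO_p\,\varpi^{-1}u .
\end{equation*}
Suppose that $L_U\oplus\Lambda_W\in\cL_p^H$ is a neighbor of $L'$. The same argument, with this lattice in place of $\Lambda$, shows that $L_U\subset N$. Taking duals gives $N^\vee\subset L_U\subset N$.

If $N=\Lambda_U$, then $L_U=\Lambda_U$. Otherwise $N/N^\vee$ has length two, and $L_U/N^\vee$ is a submodule of length one that is isotropic for the nondegenerate form $b\bmod\cO_p$. If $N/N^\vee$ is cyclic, it has only one submodule of length one. If not, it is a nondegenerate plane over the residue field, and has at most two isotropic lines.
\end{proof}

\subsection{Proof of Proposition \ref{prop:singular}}
For large $X$, put
\begin{equation*}
 Z=\sum_{p\in\cP,\ q\le X}\frac{e_p}{d_p}\,T_p,\qquad A=\sum_{p\in\cP,\ q\le X}\frac{e_p^2}{d_p}.
\end{equation*}
By \eqref{eq:degrees} we have $e_p^2/d_p\asymp q^{k-m-3}\ge q^{-1}$. So $A\to\infty$ as $X\to\infty$, by \eqref{eq:primes}. Lemma \ref{lem:moments} and the multiplicativity of $I_0$ and $I_1$ give
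\begin{equation*}
 I_0(Z^2)=A,\qquad I_1\big((Z-A)^2\big)=\sum_{p\in\cP,\ q\le X}\frac{e_p^2}{d_p^2}\big(I_1(T_p^2)-e_p^2\big)\le2A .
\end{equation*}
Let $\cE_X=\{j:\lambda_j(Z)>A/2\}$. By Chebyshev's inequality, Lemma \ref{lem:trace} and \eqref{eq:threelimits},
\begin{equation}\label{eq:chebyshev}
 \limsup_{T\to\infty}\E_T(1_{j\in\cE_X})\le\frac4A,\qquad
 \limsup_{T\to\infty}\E_T(\nu_j1_{j\notin\cE_X})\le\frac8{hA}.
\end{equation}

Choose $X_i$ and $T_i$ so that, for $X=X_i$ and all $T\ge T_i$, both means in \eqref{eq:chebyshev} are at most $1/i$. We may also arrange that $T_i$ increases and $N(T_{i-1})\le N(T_i)/i$. Let $\cE$ agree with $\cE_{X_i}$ on the range $T_i<t_j\le T_{i+1}$. For $T$ in that range, split the indices into $t_j\le T_{i-1}$, $T_{i-1}<t_j\le T_i$ and $T_i<t_j\le T$. Since $\E_T(\nu_j)$ is bounded, each part contributes $O(1/i)$ to $\E_T(1_{j\in\cE})$ and to $\E_T(\nu_j1_{j\notin\cE})$. Both means therefore tend to zero.\qed

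\subsection{Proof of Theorem \ref{thm:general}(b)}
Take $\cE$ from Proposition \ref{prop:singular}. By the Cauchy--Schwarz inequality, the indices $j\notin\cE$ contribute $o(1)$ to the second mean in \eqref{eq:threelimits}. Applying the same inequality to the indices $j\in\cE$, we get
\begin{equation*}
 \frac1{h^2}+o(1)\le\E_T(\mu_j1_{j\in\cE})\,\E_T(\nu_j).
\end{equation*}
Since $\E_T(\nu_j)\to1/h$, the result follows.\qed

\section{The range $k\ge m+3$: exact vanishing}\label{sec:exact}
Throughout this section $n+1=2r$ is even and $k\ge m+3$, so that $k>r$.

\subsection{An operator annihilated by the period}
Fix $p\in\cP$. Choose a basis $x_1,\dots,x_r,y_1,\dots,y_r$ of $\Lambda_p$ made up of mutually orthogonal hyperbolic pairs $x_i,y_i$. Let $\Lambda^+$ be spanned by the vectors $\varpi^{-1}x_i$ and $\varpi y_i$. Let $\Lambda^-$ be its image under the reflection that exchanges $x_r$ and $y_r$. Put
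\begin{equation*}
 S^\pm=K_p\Lambda^\pm\subset\cL_p .
\end{equation*}
Any isometry of $\Lambda_p$ of determinant $-1$ exchanges $S^+$ and $S^-$. The two orbits are distinct. Indeed, the images of $\Lambda^+\cap\Lambda_p$ and $\Lambda^-\cap\Lambda_p$ in $\Lambda_p/\varpi\Lambda_p$ are maximal isotropic subspaces of opposite families, and $K_p$ preserves each family.

Define $D_p\in\cH_p$ by letting $D_p(\Lambda_p,L)$ be $\pm1$ for $L\in S^\pm$, and $0$ otherwise.

\begin{lemma}\label{lem:kill}
For every continuous function $f$ on $M$ we have $P(D_pf)=0$.
\end{lemma}

\begin{proof}
Let $L\in\cL_p$. The module $L\cap U_p$ is a direct summand of $L$ of rank $k>r$, so its image in $L/\varpi L$ is not totally isotropic. Hence it contains a vector $u$ for which $Q(u)$ is a unit. The reflection
\begin{equation*}
 s_L(x)=x-\frac{2b(x,u)}{Q(u)}\,u
\end{equation*}
preserves $L$ and acts trivially on $W_p$. Write $s_0$ for a reflection obtained in this way from $\Lambda_p$. Then $s_0L=s_0s_LL$, and $s_0s_L\in H(F_p)$. So $L$ and $s_0L$ always lie in the same $H(F_p)$-orbit.

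Fix $y\in\HH^m$ and consider
\begin{equation*}
 \Phi(L)=\int_{R\backslash H_\cP}f[y,gL]\,dg ,
\end{equation*}
where $L\in\cL_p$ is viewed as the element of $\cL$ that agrees with $\Lambda$ away from $p$. This function is $H(F_p)$-invariant, and therefore $\Phi(s_0L)=\Phi(L)$. By \eqref{eq:periodintegral} and the relation $s_0S^+=S^-$,
\begin{equation*}
 P(D_pf)(y)=\sum_{L\in S^+}\Phi(L)-\sum_{L\in S^-}\Phi(L)=0 .\qedhere
\end{equation*}
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}(c)}
Define the self-adjoint operator
\begin{equation*}
 Z_p=1-\frac{D_pD_p^*}{2|S^+|}.
\end{equation*}
Since $I_0(D_pD_p^*)=\sum_L|D_p(\Lambda_p,L)|^2=2|S^+|$, we have $I_0(Z_p)=0$. By Lemma \ref{lem:macdonald}, the norm of $Z_p$ on $\ell^2(\cL_p)$ is bounded uniformly in $p$. Hence $I_0(Z_p^2)\ll1$.

Let $\pi$ be the number of $p\in\cP$ with $q\le X$, and let $Z$ be the sum of $Z_p$ over these primes. By multiplicativity $I_0(Z^2)\ll\pi$. Moreover $Z^2$ has height $X^{O(1)}$, because $|S^\pm|\le q^{O(1)}$ and $qL\subset\Lambda_p$ for $L\in S^\pm$.

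If $P\varphi_j\not\equiv0$, then Lemma \ref{lem:kill} shows that $\lambda_j(D_p)=0$ for every $p\in\cP$, and so $\lambda_j(Z)=\pi$. For all other $j$ we have $\lambda_j(Z^2)\ge0$. Applying Lemma \ref{lem:trace} to $Z^2$, we find a constant $C>0$ such that
\begin{equation*}
 \pi^2\cdot\#\{j:t_j\le T,\ P\varphi_j\not\equiv0\}\ll\sum_j\lambda_j(Z^2)e^{-t_j^2/T^2}\ll\pi T^n+X^CT^{n-1/2}.
\end{equation*}
Take $X=T^{1/(2C)}$. By \eqref{eq:primes}, the number of exceptions is $O(T^{n-\delta})$ for any $\delta<1/(2C)$.\qed

\section{Proposition \ref{prop:classone}}\label{sec:icosians}

\subsection{The construction}
Let $F=\Q(\sqrt5)$. Its totally positive units are squares, and $2$ is inert with residue field $\F_4$. Let $\mathbb B$ be the algebra of Hamilton quaternions over $F$, with reduced norm $\nr$. It is totally definite and splits at every finite place. Let $\cI\subset\mathbb B$ be the ring of icosians. We use the following classical facts (see \cite[Chapter V]{Vig}): $\cI$ is a maximal order, all its fractional right ideals are principal, and its group $\cI^1$ of elements of norm one is isomorphic to $\SL_2(\F_5)$.

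Identify $\cI_2$ with $M_2(\cO_2)$, and denote reduction modulo $2$ by a bar. The kernel of $\cI^1\to\SL_2(\F_4)$ is a normal $2$-subgroup, and so is contained in $\{\pm1\}$. The two groups have orders $120$ and $60$, so this map is onto.

Fix an additive map $\ell:M_2(\F_4)\to\F_2$ with $\ell(1)=1$, and define the group
\begin{equation*}
 J=\{1+2x:\ x\in M_2(\cO_2),\ \tr\bar x=0,\ \ell(\bar x)=0\}.
\end{equation*}
We claim that
\begin{equation}\label{eq:adjust}
 \{\alpha\in\GL_2(\cO_2):\det\alpha\equiv1\bmod4\}\subset J\,\cI^1 .
\end{equation}
After multiplying on the right by an element of $\cI^1$, we may suppose that $\alpha=1+2x$. The condition on the determinant gives $\tr\bar x=0$. Replacing $\alpha$ by $-\alpha$ replaces $\bar x$ by $\bar x+1$. So one of $\pm\alpha$ lies in $J$, which proves \eqref{eq:adjust}.

If $k=4$, let $U=\mathbb B$. If $k=3$, let $U$ be the subspace of quaternions of trace zero. In both cases we take $Q=\nr$ on $U$ and $\Lambda_U=\cI\cap U$. Over $F$ or any of its completions, the elements of $H=\SO(U)$ are the maps
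\begin{equation}\label{eq:rotation}
 z\mapsto\alpha z\beta^{-1},\qquad\nr\alpha=\nr\beta\ne0,\qquad\text{with }\alpha=\beta\text{ if }k=3 .
\end{equation}
Let $W$ be any quadratic space of signature $(m,1)$ that is positive definite at the other real place. One example is the diagonal form with coefficients $1,\dots,1,-(1+\sqrt5)/2$. Let $\Lambda_W$ be any lattice in $W$. The space $V=U\oplus W$ is anisotropic, since it is definite at one place.

Let $J_H\subset H(F_2)$ be the group of maps \eqref{eq:rotation} with $\alpha,\beta\in J$. Put $K_v=\SO(\Lambda_v)$ for $v\ne2$. Let $K_2$ be the group of all $g\in\SO(\Lambda_2)$ that act on $\Lambda_2/4\Lambda_2$ in the same way as some element of $J_H$.

\subsection{The group $\Gamma$ is torsion-free}
Let $\gamma\in\Gamma$ have finite order. As an endomorphism of $\Lambda$ it satisfies $\gamma\equiv1\pmod2$, so $\gamma^2\equiv1\pmod4$. By Minkowski's lemma $\gamma^2=1$. Thus $e=(1-\gamma)/2$ is an idempotent endomorphism of $\Lambda$.

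Suppose that $\gamma$ agrees modulo $4$ with the map \eqref{eq:rotation}, where $\alpha=1+2x$ and $\beta=1+2y$ lie in $J$. Then $\bar e$ vanishes on $\Lambda_W/2\Lambda_W$. On $\Lambda_U/2\Lambda_U\subset M_2(\F_4)$ we have
\begin{equation*}
 \bar e(z)=\bar xz+z\bar y,\qquad \bar e^{\,2}(z)=\bar x^2z+z\bar y^2=(\det\bar x+\det\bar y)\,z,
\end{equation*}
because the characteristic is $2$ and $\bar x,\bar y$ have trace zero. Since $\bar e=\bar e^{\,2}$, the map $\bar e$ acts on this space as the scalar $\det\bar x+\det\bar y$, which must be $0$ or $1$.

If $k=3$, the scalar is $0$ because $x=y$. If $k=4$ and the scalar were $1$, then taking $z=1$ would give $\bar x+\bar y=1$. This is impossible, since $\ell(\bar x)=\ell(\bar y)=0$ and $\ell(1)=1$. So $\bar e=0$. An idempotent divisible by $2$ is zero, and therefore $\gamma=1$.

\subsection{The class number is one}
Choose $\cP$ as in Section \ref{sec:notation}, and let $L=g\Lambda\in\cL^H$ with $g\in H_\cP$. We may suppose that $g_p=1$ for all but finitely many $p$. Write $g_p$ in the form \eqref{eq:rotation} with a pair $(\alpha_p,\beta_p)$, taking $\alpha_p=\beta_p=1$ when $g_p=1$. Let $n_p$ be the valuation of $\nr\alpha_p$, and put
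\begin{equation*}
 a=\prod_{p\in\cP}\varpi_p^{\,n_p}.
\end{equation*}

Consider the fractional right ideal of $\cI$ whose completion is $\alpha_p\cI_p$ at each $p\in\cP$ and $\cI_v$ at every other prime. It is principal, say equal to $\alpha\cI$. The quotient $\nr(\alpha)/a$ is a totally positive unit, and hence a square. After multiplying $\alpha$ by a unit of $\cO$ we therefore have $\nr\alpha=a$. Since $a\equiv1\pmod4$ in $\cO_2$, \eqref{eq:adjust} allows us to multiply $\alpha$ on the right by an element of $\cI^1$ so that $\alpha\in J$. In the same way the $\beta_p$ give an element $\beta\in\mathbb B\cap J$ of norm $a$. When $k=3$ we take $\beta=\alpha$.

Let $\gamma\in H(F)$ be the map \eqref{eq:rotation} given by $\alpha$ and $\beta$. At every finite $v\notin\cP$ both quaternions are units of $\cI_v$, and at $2$ they lie in $J$. Hence $\gamma\in R$. For $p\in\cP$ we have $\alpha\cI_p\beta^{-1}=\alpha_p\cI_p\beta_p^{-1}$, and intersecting with $U_p$ shows that $\gamma\Lambda=L$. Thus $R$ acts transitively on $\cL^H$, which means that $h=1$.

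\subsection{The submanifold is embedded}
Let $\sigma$ act by $-1$ on $U$ and by $1$ on $W$. It preserves $\Lambda$ and $\HH^n$, and it commutes with $J_H$. So it normalizes $\Gamma$ and induces an isometric involution of $M$. The fixed set of $\sigma$ in $\HH^n$ is $\HH^m$, and hence $Y$ is a component of the fixed set of this involution. Such a component is an embedded submanifold. This completes the proof of Proposition \ref{prop:classone}, and with it the proofs of Theorems \ref{thm:exact} and \ref{thm:decay}.\qed

\end{document}
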